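\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\BE}{\mathbb E}
\newcommand{\cA}{\mathcal A}

\title{Poisson approximation and the Gumbel law\\ for local alignments with gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the best local alignment score $M_{m,n}$ of two independent random sequences when gaps are allowed at a fixed affine cost. Significance estimates in sequence database searches rest on the formula $\BP(M_{m,n}<t)\approx\exp(-Kmne^{-\lambda t})$. It is a theorem for alignments without gaps and has been a conjecture for alignments with gaps since the 1990s. We prove it for the usual class of symmetric substitution matrices and all gap penalties above a constant threshold, and for the default nucleotide scores of BLAST with uniform letters. More generally, we prove it at every point of the logarithmic phase where a gapped form of the condition of Dembo, Karlin and Zeitouni holds. The proof combines an approximate size-bias coupling with an approximate renewal decomposition of high-scoring alignments.
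\end{abstract}

\section{Introduction and main results}

Let $X=(X_i)_{i\in\Z}$ and $Y=(Y_j)_{j\in\Z}$ consist of independent letters from a finite alphabet $\cA$, with a common law $\mu$ of full support. A scoring scheme is given by integers $\Delta\ge0$, $\delta\ge1$ and a symmetric function $s:\cA^2\to\Z$ such that
\begin{equation}\label{eq:diag}
s(a,a)\ge\max\{1,s(a,b)\},\quad a,b\in\cA.
\end{equation}
An alignment, or \emph{path}, is a finite path $\sigma$ in $\Z^2$ with steps $(1,1)$, $(1,0)$ and $(0,1)$. A diagonal step ending at $(i,j)$ earns $s(X_i,Y_j)$. A gap, that is, a maximal run of $k$ horizontal or of $k$ vertical steps, costs $\Delta+\delta k$. The total is the score $s(\sigma)$. For $u\le w$ in the coordinatewise order, $G(u,w)$ denotes the largest score of a path from $u$ to $w$, and a path attaining it is \emph{optimal}. We fix the unit of the score by assuming that the possible values of $G$ have greatest common divisor one. The local alignment score of Smith and Waterman \cite{SW} is
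$$
M_{m,n}=\max\{G(u,w):0\le u\le w\le(m,n)\}.
$$

The problem treated here is whether there are constants $K,\lambda\in(0,\infty)$ with
\begin{equation}\label{eq:gumbel}
\sup_{t\in\Z}\big|\BP(M_{m,n}<t)-\exp(-Kmne^{-\lambda t})\big|\to0
\quad\text{as } m,n\to\infty,\ \frac{\log m}{\log n}\to1.
\end{equation}
When gaps are forbidden, this is the Karlin--Altschul formula \cite{KA}, proved by Dembo, Karlin and Zeitouni \cite{DKZ}. Its extension to alignments with gaps was proposed on the basis of heuristics and simulations \cite{WV,AG}, and it is used in gapped BLAST \cite{BLAST}. As an example of what is shown below, \eqref{eq:gumbel} holds for uniform nucleotides with match score $2$, mismatch score $-3$ and gap cost $5+2k$ (see Theorem \ref{thm:dna}).

To state the results, put $\gamma=\lim_n n^{-1}\BE[G(0,(n,n))]$. The scheme is in the \emph{logarithmic phase} if $\gamma<0$ \cite{AW}. In this case the function
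$$
\psi(\theta)=\lim_{n\to\infty}n^{-1}\log\BE\big[e^{\theta G(0,(n,n))}\big]
$$
has a unique positive zero, which we call $\lambda$. If $\BE[s(X_1,Y_1)]<0$, let $\lambda_0$ be the positive solution of $\BE[e^{\lambda_0s(X_1,Y_1)}]=1$. For $\theta>0$ we write
$$
m_\theta(a)=\sum_{b\in\cA}\mu(b)e^{\theta s(a,b)}\quad\text{and}\quad g(\theta)=\sum_{k\ge1}e^{-\theta(\Delta+\delta k)}.
$$

\begin{theorem}\label{thm:explicit}
Let $\BE[s(X_1,Y_1)]<0$. Assume that for some $p>1$ and $\theta>\lambda_0(p+1)/(2p)$,
\begin{equation}\label{eq:explicit}
\|m_\theta\|_{L^p(\mu)}\,(1+g(\theta))^2<1.
\end{equation}
Then $\gamma<0$, and \eqref{eq:gumbel} holds for some $K\in(0,\infty)$.
\end{theorem}

For any $\mu$ and $s$ with negative mean score, \eqref{eq:explicit} is satisfied once $\Delta+\delta$ exceeds a constant (see Theorem \ref{thm:large}).

Our second theorem contains the first and does not ask for large gap penalties. Define
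$$
H=\sup_{w\ge0}G(0,w)\quad\text{and}\quad\pi_t=\BP(H\ge t\mid X).
$$
A score $t$ has probability $e^{-\lambda t+o(t)}$. We require that less than half of this exponent is due to one of the sequences alone, in the sense that for some $\varepsilon_0>0$,
\begin{equation}\label{eq:E}
\BP\big(H\ge t,\ \pi_t>e^{-(\lambda/2+\varepsilon_0)t}\big)=O\big(e^{-(\lambda+\varepsilon_0)t}\big),\quad t\to\infty.\tag{E}
\end{equation}
This is the counterpart of condition (E$'$) in \cite{DKZ}, which expresses the same requirement for alignments without gaps through relative entropies.

\begin{theorem}\label{thm:main}
Assume $\gamma<0$ and \eqref{eq:E}. Then there is a constant $K\in(0,\infty)$ such that, as $t\to\infty$ through the integers,
\begin{equation}\label{eq:ratio}
\BP(M_{m,n}\ge t)=(1+o(1))\big(1-\exp(-Kmne^{-\lambda t})\big)
\end{equation}
uniformly in $t^4\le m,n\le e^{(\lambda+\varepsilon_0)t/2}$. In particular, \eqref{eq:gumbel} holds.
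\end{theorem}

Since the error in \eqref{eq:ratio} is relative, the theorem also covers small $p$-values. Its hypothesis has a finite form, in which $|\cdot|$ is the $\ell^1$-norm.

\begin{proposition}\label{prop:finite}
Let $\gamma<0$. Then \eqref{eq:E} holds if and only if there are $L\in\N$, $p>1$ and $\theta>\lambda(p+1)/(2p)$ with
\begin{equation}\label{eq:finite}
e^{\theta\Delta}\sum_{w\ge0:\,|w|\in\{L,L+1\}}\big\|\BE[e^{\theta G(0,w)}\mid X]\big\|_{p}<1.
\end{equation}
\end{proposition}

\begin{remark}
\begin{itemize}
\item[(i)] One has $\lambda<\theta'$ if and only if $\BE[e^{\theta'G(0,(n,n))}]>1$ for some $n$ (for $\theta'>0$). Hence, whenever \eqref{eq:E} is true, a finite computation certifies it.
\item[(ii)] We do not prove that \eqref{eq:E} holds throughout the logarithmic phase, so the conjecture remains open in that generality. In particular, we have not checked \eqref{eq:finite} for the matrix BLOSUM62 with gap cost $11+k$.
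\end{itemize}
\end{remark}

For fixed gap penalties, the earlier results known to us are bounds or concern the logarithmic scale. Arratia and Waterman \cite{AW} found the phase transition, and Zhang \cite{Zh} showed that $M_{n,n}/\log n$ converges. Grossmann and Yakir \cite{GY} identified the exponential rate of the tail with the zero of $\psi$. Chan \cite{Ch1,Ch2} obtained upper bounds and a test for the logarithmic phase by summing over all alignments, and \eqref{eq:explicit} is an $L^p$-version of such a test. Sharper approximations are due to Neuhauser \cite{Ne}, for matches with a restricted number of insertions and deletions, and to Siegmund and Yakir \cite{SY}, who either bound the number of gaps or let $\Delta$ grow with $t$. In our setting the number of gaps is unrestricted and the scoring scheme does not depend on $t$. We are not aware of an earlier proof of \eqref{eq:gumbel} for any such scheme.

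The Poisson approximation rests on an idea of Pianoforte and Schulte \cite{PS}: a coupling needs to satisfy the size-bias identity only up to summable errors. The difficulty it removes is that an unusual segment of $X$ may align well with very many segments of $Y$. Condition \eqref{eq:E} does not control the resulting second moment, which enters the classical bounds. With an approximate coupling, only the probability of such a segment matters.

This leaves the probability of a high score in a box of polynomial size. We bound it up to constants by the differential inequality that goes with the bubble condition for self-avoiding walks \cite[Section 1.5]{MS}, and we pass from generating functions to coefficients as in \cite{Hu}. To obtain the constant $K$, we cut alignments at long exact matches. This step is modelled on Kesten's pattern argument \cite{Ke} and on Ornstein--Zernike theory \cite{CC}. Here the cuts give only an approximate factorization, because letters on opposite sides of a cut can be aligned with each other.

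Section \ref{sec:proofs} contains the proofs, and Section \ref{sec:appl} treats concrete scoring schemes.

\section{Proof of the main results}\label{sec:proofs}

\subsection{An approximate size-bias coupling}

We use the following part of \cite[Theorem 1.3]{PS}. Let $W$ and $Z$ be random variables on one probability space with values in $\N_0$ and $\Z$. Let $P_\nu$ be Poisson distributed with mean $\nu>0$, and put $q_{i-1}=i\BP(W=i)-\nu\BP(W+Z=i-1)$ for $i\in\N$. Then
\begin{equation}\label{eq:PS}
d_{TV}(W,P_\nu)\le(1\wedge\nu)\BE[|Z|]+(1\wedge\nu^{-1/2})\sum_{i\ge0}|q_i|.
\end{equation}

\begin{lemma}\label{lem:U}
Let $\xi_1,\dots,\xi_k,\eta_1,\dots,\eta_l$ be i.i.d.\ and let $h$ be a symmetric measurable $\{0,1\}$-valued function. Put $\pi(x)=\BE[h(x,\eta_1)]$, assume $q=\BE[\pi(\xi_1)]>0$, and let $W=\sum_{a,b}h(\xi_a,\eta_b)$ and $\nu=klq$. Then for all $y>0$,
$$
d_{TV}(W,P_\nu)\le\nu\Big(\frac1k+\frac1l+2(k+l)y+\frac4q\,\BE\big[\pi(\xi_1)\mathbf 1\{\pi(\xi_1)>y\}\big]\Big).
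$$
\end{lemma}

\begin{proof}
Let $W_0$ be the part of the sum with $a,b\ge2$ and let $Z=W_0-W$, so that $\BE[|Z|]\le(k+l)q$. Write $\BP^*$ for the conditional probability given $h(\xi_1,\eta_1)=1$. By symmetry $i\BP(W=i)=\nu\BP^*(W=i)$, and $W_0$ has the same law under $\BP$ and $\BP^*$. Thus
$$
\sum_{i\ge0}|q_i|\le2\nu\,\BP^*(W\ne W_0+1).
$$
The $\BP^*$-probability that $h(\xi_1,\eta_b)=1$ for some $b\ge2$ is at most
$$
ly+\BP^*(\pi(\xi_1)>y)=ly+q^{-1}\BE\big[\pi(\xi_1)\mathbf 1\{\pi(\xi_1)>y\}\big].
$$
The same holds with the two samples interchanged, and \eqref{eq:PS} gives the claim.
\end{proof}

\subsection{Elementary properties of the scores}

From now on $\gamma<0$, unless stated otherwise. Positive constants $c,C$ may change from line to line and depend only on $\mu$, the scoring scheme and the constants in \eqref{eq:E}. Further dependence is shown by an index. We put $s_*=\max s$. The \emph{length} of a path from $u$ to $w$ is $|w-u|$, and the \emph{level} of a point is the sum of its coordinates. For words $x,y$ we also write $G(x,y)$ for the best score of an alignment of all of $x$ with all of $y$. The random variables
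$$
H^-(v)=\sup_{u\le v}G(u,v)\quad\text{and}\quad H^+(v)=\sup_{w\ge v}G(v,w)
$$
are independent copies of $H$. Three facts will be used repeatedly.
\begin{itemize}
\item[(P1)] Cutting a path at a vertex lowers the total score by an amount in $[0,\Delta]$, and by nothing if the vertex is adjacent to a diagonal step. Hence $G$ is superadditive, and the score of a subpath of an optimal path is within $2\Delta$ of the optimum for its endpoints.
\item[(P2)] The values of $G$ and $H^\pm$ change by at most $C$ if an argument is moved by one unit. These values and all path scores change by at most $C$ if one letter is changed. So if such quantities share a bounded number of letters, we can make them independent at a bounded cost by resampling these letters.
\item[(P3)] For a letter $a$ and words $x,y$ we have $G(ax,ay)=G(xa,ya)=s(a,a)+G(x,y)$. Consequently, if the diagonal step from $v$ to $v'$ aligns $a$ with $a$, then $H^+(v)=s(a,a)+H^+(v')$ and $H^-(v')=s(a,a)+H^-(v)$.
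\end{itemize}
Only (P3) needs an argument. If the two copies of $a$ are not aligned with each other, at most one of them is aligned with another letter. Aligning them with each other instead does not increase the gap costs and, by \eqref{eq:diag}, does not decrease the other terms.

For $w\ge0$ let $\varphi_w(\theta)=\BE[e^{\theta G(0,w)}]$.

\begin{lemma}\label{lem:basic}
The number $\lambda$ is well defined, and it is the largest $\theta$ such that $\varphi_w(\theta)\le1$ for all $w$. For $0<\theta<\lambda$ we have $\varphi_w(\theta)\le e^{-c_\theta|w|}$. Moreover, for $m,n,t\in\N$,
\begin{equation}\label{eq:long}
\BP\big(\text{a path of score $\ge0$ and length $>t^2$ meets }[0,m]\times[0,n]\big)\le Cmne^{-ct^2}.
\end{equation}
\end{lemma}

\begin{proof}
Superadditivity and the symmetry between $X$ and $Y$ give, for $\theta>0$,
$$
2\BE[G(0,w)]\le\gamma|w|\quad\text{and}\quad\varphi_w(\theta)^2\le\varphi_{(|w|,|w|)}(\theta)\le e^{|w|\psi(\theta)}.
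$$
By the bounded differences inequality, $\log\varphi_w(\theta)\le(\theta\gamma/2+C\theta^2)|w|$. So the convex function $\psi$, which vanishes at $0$, is negative for small $\theta>0$. It is positive for large $\theta$ by \eqref{eq:diag}. This proves the first two assertions. For \eqref{eq:long}, sum the bound $\BP(G(u,u+d)\ge0)\le\varphi_d(\lambda/2)$ over $|d|>t^2$ and over the at most $mn(2+|d|)^2$ relevant points $u$.
\end{proof}

Suppose that a word $f$ of length $R\in6\N$ occurs in both sequences directly after the point $v$. The \emph{diagonal} of this occurrence is the segment from $v$ to $v+(R,R)$, and its \emph{centre} is the midpoint. We call $f$ \emph{$\kappa$-rigid} if, whatever the other letters are, every optimal path that comes within distance $\kappa$ of both the first and the last third of the diagonal passes through the centre with two diagonal steps.

\begin{lemma}\label{lem:rigid}
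\begin{itemize}
\item[a)] For fixed $\kappa$, a word with law $\mu^R$ is $\kappa$-rigid with probability tending to one as $R\to\infty$.
\item[b)] For every $J\in\N$ there are pairs of words $(x_j,y_j)$, $1\le j\le J$, such that the numbers $G(x_j,y_j)$ are consecutive integers.
\end{itemize}
\end{lemma}

\begin{proof}
Define the defect of a path as $\frac12\sum s(a,a)$ minus its score, where $a$ runs over the letters of both sequences that it covers. By \eqref{eq:diag}, each step contributes a non-negative amount. A step contributes at least one if it is not diagonal or has non-positive score.

Consider an optimal path as in the definition. By (P1) and (P2), its part between the two visits has defect at most $C_\kappa$. This part therefore stays within distance $C_\kappa$ of the diagonal, and along each half of the middle third it has a run of $c_\kappa R$ diagonal steps with positive scores. Since $\gamma<0$, some pair of letters has negative score. Hence, with probability tending to one, there is no $d$ with $0<|d|\le C_\kappa$ such that $s(f_i,f_{i+d})>0$ for $c_\kappa R$ consecutive indices $i$. Then both runs lie on the diagonal. Between them, the diagonal is the only path of defect zero, so the optimal path follows it. This shows a).

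If $f$ is $\kappa$-rigid and $\kappa$ exceeds the total length of the words $x,y,x',y'$, then (P1) and (P3) yield
$$
G(xfx',yfy')=G(x,y)+G(f,f)+G(x',y').
$$
Thus, for any two finite sets of values of $G$, a translate of their sumset consists of values of $G$. Take a finite set of values that contains $0$ and has greatest common divisor one. Its $k$-fold sumset contains $J$ consecutive integers for large $k$, which gives b).
\end{proof}

\subsection{Distant paths}

In this and the next two subsections we assume \eqref{eq:E}. For $w=(i,j)$ let $T_w$ be the operator between $L^2(\mu^i)$ and $L^2(\mu^j)$ with kernel $e^{\lambda G(x,y)/2}$.

\begin{lemma}\label{lem:norm}
For all $w\ge0$, the operator norm satisfies $\|T_w\|\le Ce^{-c|w|}$.
\end{lemma}

\begin{proof}
The part of the kernel where $G\le\kappa|w|$ has squared Hilbert--Schmidt norm at most $e^{\lambda\kappa|w|/2}\varphi_w(\lambda/2)$. This is at most $e^{-c|w|}$ for a small $\kappa>0$.

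Now consider the kernel $e^{\lambda r/2}\mathbf 1\{G=r\}$ for an integer $r>\kappa|w|$. Call a word $x$ heavy if
$$
\BP\Big(\sup_{l}G(x,Y_1\cdots Y_l)\ge r\Big)>e^{-(\lambda/2+\varepsilon_0)r}.
$$
If $X$ begins with a heavy word, then $\pi_r$ exceeds the same bound. By \eqref{eq:E} and symmetry, the part of the kernel where $x$ or $y$ is heavy has Hilbert--Schmidt norm at most $Ce^{-\varepsilon_0r/2}$. The remaining part has row and column integrals at most $e^{-\varepsilon_0r}$, which bounds its norm by Schur's test. Summing over $r$ finishes the proof.
\end{proof}

We fix $L\in\N$ with
\begin{equation}\label{eq:L}
e^{\lambda\Delta/2}\sum_{|w|\in\{L,L+1\}}\|T_w\|\le\frac12
\end{equation}
and put $A=L+1$. Two paths are \emph{distant} if no vertex of one is within distance $A$ of a vertex of the other. Let
$$
F(u,w;u',w')=\max e^{\lambda(s(\sigma)+s(\beta))/2},
$$
where the maximum runs over distant paths $\sigma$ from $u$ to $w$ and $\beta$ from $u'$ to $w'$, and $\max\emptyset=0$. We also need a modified law of the letters. To \emph{tie} a diagonal step means to replace its two independent letters by two copies of one letter with law $\mu$.

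\begin{lemma}\label{lem:far}
\begin{itemize}
\item[a)] We have $\BE[F(u,w;u',w')]\le Ce^{-c(|w-u|+|w'-u'|)}$.
\item[b)] Fix a path $\tau$ from $u_0\ge u$ to $w_0\le w$ and tie some of its diagonal steps. Restrict the maximum to concatenations $\sigma=\sigma_1\tau\sigma_2$, and replace $s(\sigma)$ by $s(\sigma_1)+s(\sigma_2)$. Then the bound in a) holds with $|u_0-u|+|w-w_0|$ in place of $|w-u|$, and the constants do not depend on $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut each of $\sigma$ and $\beta$ successively into pieces of length $L$ or $L+1$ and a last piece of length less than $L$. Attach to a piece from $a$ to $a'$ the kernel $e^{\lambda G(a,a')/2}$. We claim that, for fixed cut points coming from distant paths, the expected product of the kernels is at most the product of their operator norms. Given the claim, a) follows from (P1) and \eqref{eq:L} by summing over the cut points.

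Extend $\beta$ by diagonal rays at both ends. A vertex of $\sigma$ that lies directly above or directly to the left of a vertex of $\beta$ is on one side of this curve. A vertex directly below or to the right is on the other side. Vertices of both kinds cannot occur. Indeed, $\sigma$ would meet one of the rays between them, and by monotonicity one of the two vertices would then share no coordinate with a vertex of $\beta$. By symmetry we may assume that only the first kind occurs.

Call the $X$-letters of a piece of $\sigma$ its inputs and the $Y$-letters its outputs, and use the opposite convention for $\beta$. Order all pieces by the level of their first vertex. A letter belongs to at most one piece of each path. If it belongs to two pieces, then, since the paths are distant and pieces have length at most $A$, it is an output of the earlier one and an input of the later one.

Start from the constant function $1$. For each piece in turn, multiply by its kernel and integrate out its inputs. The current function never depends on the outputs of the next piece, so each step multiplies the $L^2$-norm by at most the operator norm of the kernel. This proves the claim.

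For b), cut $\sigma_1$, $\sigma_2$ and $\beta$ as before. Treat each tied step as a further piece of $\sigma$, with kernel $\mathbf 1\{a=b\}/\mu(a)$. This kernel is the density of the tied law and has operator norm one, so the same argument applies.
\end{proof}

\subsection{The order of the tail}

For $t\in\N$ define
$$
B_t=[0,t^3]^2\cap\Z^2\quad\text{and}\quad K_t=t^{-6}e^{\lambda t}\,\BP(M_{t^3,t^3}\ge t),
$$
and for $x\in\R$ let $\rho(x)=e^{\lambda x}\BP(H\ge x)$.

\begin{proposition}\label{prop:order}
For all $x\in\R$,
\begin{equation}\label{eq:upper}
\BP(H\ge x)\le\sum_{w\ge0}\BP(G(0,w)\ge x)\le Ce^{-\lambda x}.
\end{equation}
For all large $t$, both $K_t$ and $\rho(t)$ lie in $[c,C]$.
\end{proposition}

\begin{proof}
\emph{Step 1: the generating function.} Let $\chi(\theta)=\sum_w\varphi_w(\theta)$ and $\lambda/2\le\theta<\lambda$. Then
$$
\chi(\theta)^2=\sum_{0\le v\le w}\BE\big[e^{\theta(G(0,v)+G(v,w))}\big].
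$$
For each $w$ choose an optimal path $\beta$ from $0$ to $w$, and let $D$ be a large constant. By superadditivity, the points $v$ within distance $D$ of $\beta$ contribute at most $C_D\sum_w(1+|w|)\varphi_w(\theta)$.

For any other $v$, concatenate optimal paths from $0$ to $v$ and from $v$ to $w$, and take the maximal subpath through $v$ that is distant from $\beta$. Its endpoints $e_1,e_2$ are within distance $A+2$ of vertices $a_1,a_2$ of $\beta$. Also $|e_2-e_1|\ge D-A-2$, so $a_1\le a_2$. By (P1) and (P2), both this subpath and the part of $\beta$ from $a_1$ to $a_2$ have score at least $G(e_1,v)+G(v,e_2)-C$. Therefore
$$
e^{\theta(G(0,v)+G(v,w))}\le Ce^{\theta G(0,e_1)}\,F(e_1,e_2;a_1,a_2)^{\theta/\lambda}\,e^{\theta G(e_2,w)}.
$$
The three factors share a bounded number of letters. By (P2), Jensen's inequality and Lemma \ref{lem:far} a), these $v$ contribute at most
$$
C\chi(\theta)^2\sum_{|d|\ge D-A-2}(1+|d|)^2e^{-c|d|},
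$$
which is at most $\chi(\theta)^2/2$ for large $D$. Hence $\chi^2\le C\sum_w(1+|w|)\varphi_w$.

Since $\log\varphi_w$ is convex and $\varphi_w(\lambda/4)\le e^{-c|w|}$, we have
$$
c|w|\varphi_w\le\Big(\theta-\frac\lambda4\Big)\varphi_w'+\varphi_w\log\frac1{\varphi_w}
\le\Big(\theta-\frac\lambda4\Big)\varphi_w'+\frac c2|w|\varphi_w+e^{-c|w|/2}.
$$
Summing over $w$ gives $\chi^2\le C(1+\max\{\chi',0\})$. If the convex function $\chi$ is unbounded as $\theta\uparrow\lambda$, it follows that $(-1/\chi)'\ge c$ near $\lambda$. In either case,
\begin{equation}\label{eq:chi}
\chi(\theta)\le\frac C{\lambda-\theta},\quad\lambda/2\le\theta<\lambda.
\end{equation}

\emph{Step 2: the first moment.} Put $V(t)=e^{\lambda t}\sum_w\BP(G(0,w)\ge t)$ for $t\in\N_0$. Cutting an optimal path where its score first reaches $r\ge1$ shows that
\begin{equation}\label{eq:sub}
V(r+t+s_*)\le e^{\lambda s_*}V(r)V(t).
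\end{equation}
By \eqref{eq:chi} with $\theta=\lambda-1/n$ we have $\sum_{t\le n}V(t)\le Cn$. So for each $n$ there is $r\in\{1,\dots,n\}$ with $V(r)+V(n-r)\le C$, and \eqref{eq:sub} shows that $V$ is bounded. This proves \eqref{eq:upper} for $x\ge0$. For $x<0$ use the bound $\chi(\lambda/2)e^{-\lambda x/2}$.

If $e^{\lambda s_*}V(r)<1$ for some $r\ge1$, then $V$ decays exponentially by \eqref{eq:sub}, and $\chi(\theta)<\infty$ for some $\theta>\lambda$. As $\varphi_{kw}\ge\varphi_w^k$, this forces $\varphi_w(\theta)\le1$ for all $w$, contrary to Lemma \ref{lem:basic}. Thus $V(r)\ge e^{-\lambda s_*}$ for all $r\ge1$.

\emph{Step 3: the second moment.} Let $\Xi$ count the pairs $u\le w$ in $B_t$ with $G(u,w)\ge t$. By Step 2 and Lemma \ref{lem:basic}, $\BE[\Xi]\ge ct^6e^{-\lambda t}$ for large $t$. Consider two such pairs, with optimal paths $\sigma$ and $\beta$. Both paths have length at least $t/s_*$. By Markov's inequality and Lemma \ref{lem:far} a), the case that they are distant contributes at most $Ct^{24}e^{-(\lambda+c)t}$ to $\BE[\Xi^2]$.

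Otherwise let $e_1$ and $e_2$ be the first and last vertices of $\sigma$ within distance $A$ of $\beta$. There are vertices $a_1\le a_2$ of $\beta$ with $|a_i-e_i|\le3A$. (If the nearest vertices come in the wrong order, their distance is at most $2A$, and we use one of them twice.) The part of $\sigma$ strictly before $e_1$ is distant from the part of $\beta$ up to $a_1$. Let $F^-$ be the value of $F$ for the endpoints of these two parts; if the first part is empty, use $e^{\lambda G/2}$ for the endpoints of the second. Define $F^+$ likewise at the other end. Adding the scores of $\sigma$ and $\beta$ and using (P1) and (P2), we get
$$
G(e_1,e_2)\ge t-\lambda^{-1}\log(F^-F^+)-C.
$$
Fix $e_1$ and the positions of the endpoints in $F^-$ and $F^+$ relative to $e_1$ and $e_2$, respectively. By (P2) and \eqref{eq:upper}, the probabilities of this inequality, summed over $e_2$, are at most $Ce^{-\lambda t}\BE[F^-]\BE[F^+]$. The expectations are summable over the relative positions by Lemmas \ref{lem:basic} and \ref{lem:far}. Hence $\BE[\Xi^2]\le Ct^6e^{-\lambda t}$.

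The Cauchy--Schwarz inequality now gives $K_t\ge c$. A union bound gives $K_t\le4\rho(t)\le C$, which completes the proof.
\end{proof}

\subsection{Convergence of the prefactor}

\begin{proposition}\label{prop:K}
The sequence $K_t$ converges to a limit $K\in(0,\infty)$.
\end{proposition}

The proof selects one cut in almost every cluster of high-scoring paths. This needs some definitions.

Fix $J\in\N$ and words $(x_j,y_j)$ as in Lemma \ref{lem:rigid} b). For $A$-rigid words $f,f'$ of length $R$, to be chosen, the $j$-th \emph{block} is the pair $(fx_jf',fy_jf')$. By (P3), the optimal scores $s_1,\dots,s_J$ of the blocks are consecutive integers. Each is attained by a fixed \emph{block path}, which follows the diagonals of $f$ and $f'$.

Give the points of $\Z^2$ independent uniform marks in $[0,1]$, independent of the letters. Let $I_1,\dots,I_J$ be disjoint subintervals of $[0,1]$. A point $v$ is a \emph{gate} of type $j$ if the $j$-th block starts at $v$ and the mark of $v$ lies in $I_j$. The point where the block ends is denoted by $v^+$. For a small $\omega\in(0,1)$ we choose the lengths of the intervals so that
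\begin{equation}\label{eq:gate}
\BP(v\text{ is a gate of type }j)=\frac\omega Je^{-\lambda s_j}.
\end{equation}
The \emph{reference path} $\sigma_v$ of a gate consists of a path attaining $H^-(v)$, the block path, and a path attaining $H^+(v^+)$. Ties are broken without using the marks. Its score is
$$
S(v)=H^-(v)+s_j+H^+(v^+).
$$

Let $r,N,t\in\N$, and let $D$ be the largest length of a block path. A gate $v$ is called
\begin{itemize}
\item \emph{active} if $r\le H^-(v)\le r+N$ and $S(v)\ge t$;
\item \emph{bypassed} if some path in $B_t$ with score at least $t$ is distant from the first or the last third of one of its two diagonals;
\item \emph{crowded} if the first centre of another gate is the endpoint of a diagonal step of the block path, or of one of the last $D$ diagonal steps of $\sigma_v$ before $v$.
\end{itemize}

\begin{lemma}\label{lem:gates}
Given $J\in\N$ and $\varepsilon>0$, one can choose $f$, $f'$ and $\omega$ such that for all $r,N,t\in\N$ and $v\in B_t$,
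$$
\BP(v\text{ is an active gate that is bypassed or crowded})\le\varepsilon\omega Ne^{-\lambda t}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:upper} and \eqref{eq:gate}, $v$ is an active gate with probability at most $C\omega Ne^{-\lambda t}$. Given the letters and the mark of $v$, it is crowded with probability at most $2D\sum_j|I_j|$. For fixed $f,f'$ this tends to zero with $\omega$. It remains to choose $f,f'$ so that bypasses are rare.

Condition on $v$ being a gate of type $j$, and let $\beta$ be a bypassing path. Take the maximal subpath of $\sigma_v$ that contains the third in question and is distant from $\beta$. Write it as $\sigma_1\tau\sigma_2$, where $\tau$ is its part on the block path, and let $e_1,e_2$ be its endpoints. Note that $s(\tau)\ge R/3-C_J$.

If $e_1$ is the first vertex of $\sigma_v$, we call the left end \emph{free} and let $a_1$ be the first vertex of $\beta$. Otherwise we call it \emph{attached} and choose a vertex $a_1$ of $\beta$ with $|a_1-e_1|\le A+2$. We define $a_2$ in the same way at the right end. For large $R$ we have $a_1\le a_2$. Let $\beta'$ be the part of $\beta$ between these vertices.

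The part of $\sigma_v$ before $e_1$ has score at least $H^-(e_1)-C_J$. This follows from (P1) if $e_1\le v$, and from (P2) and (P3) if $e_1$ lies on the block path. So the part of $\beta$ before $a_1$ scores at most $C_J$ more than the part of $\sigma_v$ before $e_1$. The same is true at the right end. Since $s(\beta)\ge t$, we obtain
\begin{equation}\label{eq:rival}
s(\beta')\ge s(\sigma_1)+s(\sigma_2)+R/3-(S(v)-t)-C_J.
\end{equation}

Fix the configuration $z$, which consists of $e_1,e_2,a_1,a_2$ and the kinds of the two ends. Let $F_z$ be the corresponding maximum from Lemma \ref{lem:far} b). Put $g_1=G(e_1\wedge v,v)$ and $g_2=G(v^+,e_2\vee v^+)$. By (P1), $s(\sigma_i)\ge g_i-2\Delta$, so \eqref{eq:rival} implies
\begin{equation}\label{eq:Fz}
e^{\lambda(g_1+g_2)}\le C_Je^{\lambda(S(v)-t)/2-\lambda R/6}F_z.
\end{equation}
Fix also the values $H^-(v)=k$ and $H^+(v^+)=k'$, so that $S(v)=k+s_j+k'$. If the left end is free, then $k=g_1$. If it is attached, then $H^-(e_1\wedge v)\ge k-g_1-\Delta$, and this variable shares a bounded number of letters with $(g_1,g_2,F_z)$. The right end is analogous. By (P2) and \eqref{eq:upper}, given the letters that determine $(g_1,g_2,F_z)$, these requirements have probability at most $Ce^{-\lambda(k+k'-g_1-g_2)}$. With \eqref{eq:Fz}, the event specified by $z,k,k'$ thus has probability at most
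$$
C_Je^{-\lambda(k+k')}e^{\lambda(k+s_j+k'-t)/2-\lambda R/6}\,\BE_j[F_z],
$$
where $\BE_j$ denotes expectation given the $j$-th block at $v$. We sum over $r\le k\le r+N$ and $k'\ge t-k-s_j$ and use \eqref{eq:gate}. The probability that $v$ is an active and bypassed gate is then at most
\begin{equation}\label{eq:Phi}
C_Je^{-\lambda R/6}\,\Phi(f,f')\,\omega Ne^{-\lambda t},\quad\text{where }\Phi(f,f')=\sum_j\sum_z\BE_j[F_z].
\end{equation}
If both ends are free, then $|a_1-v|\le2t^3\le2s_*^3|a_2-a_1|^3$. We let $z$ run over all configurations in which attached ends satisfy $|a_i-e_i|\le A+2$, a free left end satisfies $e_1\le v$, a free right end satisfies $e_2\ge v^+$, and $|a_1-v|\le2s_*^3|a_2-a_1|^3$ if both ends are free. Then $\Phi$ does not depend on $r,N,t$ or $v$.

Now let $f,f'$ be independent with law $\mu^R$. This amounts to tying the steps of their diagonals. Prescribing the letters of $x_j,y_j$ costs a factor $C_J$. Tied steps outside $\tau$ occur only beyond an attached end, so only a bounded number of them involve letters of $F_z$, and they cost a factor $C$. Lemma \ref{lem:far} b) therefore applies and shows that the mean of $\Phi(f,f')$ is at most $C_JR^2$. Here $R^2$ accounts for the positions of $e_1,e_2$ on the block path. By Markov's inequality and Lemma \ref{lem:rigid} a), for large $R$ there are $A$-rigid words $f,f'$ with $\Phi(f,f')\le C_JR^2$. In view of \eqref{eq:Phi}, it suffices to take $R$ large.
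\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
Take $J\in\N$ and a small $\varepsilon>0$, choose $f,f',\omega$ as in Lemma \ref{lem:gates}, and put $N=\lceil1/(\omega\sqrt\varepsilon)\rceil$. The constants $c,C$ below do not depend on $J$, $\varepsilon$ or $r$. The terms $o(1)$ refer to $t\to\infty$ and are uniform in $r$.

We say that a gate $v$ of type $j$ \emph{precedes} a point $a\ge v^+$ if
$$
r\le H^-(v)\le r+N\quad\text{and}\quad H^-(a)=H^-(v)+s_j+G(v^+,a).
$$
This relation is transitive by superadditivity. A point is \emph{fresh} if no gate precedes it. Freshness of $v$ is independent of the mark of $v$ and of the letters after $v$. Define
$$
\alpha_r(i)=\omega e^{\lambda(r+i)}\BP(H^-(0)=r+i,\ 0\text{ is fresh}),\qquad\bar\rho(x)=\frac1J\sum_{j=1}^J\rho(x-s_j).
$$
By independence and \eqref{eq:gate}, a given point is a fresh active gate with probability $e^{-\lambda t}Q_r(t)$, where
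\begin{equation}\label{eq:Q}
Q_r(t)=\sum_{i=0}^N\alpha_r(i)\bar\rho(t-r-i).
\end{equation}
We compare $Q_r(t)$ with $K_t$. By \eqref{eq:long}, we may discard the event that a path of non-negative score and length more than $t^2$ meets $B_t$. Let $B_t^\circ$ be the set of points of $B_t$ at distance more than $t^2$ from the boundary.

\emph{Step 1: at most one gate.} We claim that $B_t^\circ$ contains at most one fresh active gate that is neither bypassed nor crowded. Suppose that $v\ne v'$ are two such gates, where the level of $v$ is at most that of $v'$. By rigidity, every optimal path in $B_t$ with score at least $t$ passes diagonally through both centres of both gates. Apply this to an optimal path between the endpoints of $\sigma_{v'}$. By (P1) and (P3) its score is $S(v')$, so $\sigma_{v'}$ is itself optimal.

Hence $\sigma_{v'}$ passes diagonally through the centres $b_1,b_2$ of $v$. Since $v'$ is not crowded, at least $D$ diagonal steps lead from $b_1$ to $v'$, and so $v^+\le v'$. If $v$ has type $j$, then (P1) and (P3) give
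$$
H^-(v')\le H^-(b_1)+G(b_1,b_2)+G(b_2,v')=H^-(v)+s_j+G(v^+,v')\le H^-(v').
$$
Thus $v$ precedes $v'$, a contradiction. This proves the claim.

An active gate in $B_t^\circ$ forces $M_{t^3,t^3}\ge t$. Taking expectations and using Lemma \ref{lem:gates}, we obtain
\begin{equation}\label{eq:Qupper}
Q_r(t)\le K_t+C\sqrt\varepsilon+o(1).
\end{equation}
Letting $t\to\infty$ here and using Proposition \ref{prop:order}, we see that
\begin{equation}\label{eq:mass}
\sum_{i=0}^N\alpha_r(i)\le C,\quad r\in\N.
\end{equation}

\emph{Step 2: at least one gate.} Let $t\ge r+N$. By \eqref{eq:mass} there is a set $I=\{k,\dots,k+s_*-1\}\subset[r,r+N]$ with
\begin{equation}\label{eq:window}
\sum_{l\in I}e^{\lambda l}\,\BP(H^-(0)=l,\ 0\text{ is fresh})\le\frac C{\omega N}\le C\sqrt\varepsilon.
\end{equation}
If $M_{t^3,t^3}\ge t$, then $H^-(w)\ge t$ for some $w\in B_t$. By \eqref{eq:upper} we may assume $w\in B_t^\circ$, at the cost of a probability $O(t^5e^{-\lambda t})$. On a path attaining $H^-(w)$, let $a$ be the first vertex where the score reaches $k$. This vertex follows a diagonal step, so $H^-(a)\in I$ and $H^-(a)+G(a,w)\ge t$. By \eqref{eq:upper} and \eqref{eq:window}, the probability that $B_t$ contains a fresh point $a$ with $H^-(a)\in I$ and $H^-(a)+H^+(a)\ge t$ is at most $C\sqrt\varepsilon\,t^6e^{-\lambda t}$.

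Suppose that $a$ is not fresh. Every gate preceding $a$ lies, together with its block path, on a path of score at least $t$ that ends at $w$. So it is active and belongs to $B_t$. By transitivity, one of minimal level is fresh. It follows that $K_t\le Q_r(t)+C\sqrt\varepsilon+o(1)$. Together with \eqref{eq:Qupper}, this gives $t_0=t_0(J,\varepsilon)$ such that
\begin{equation}\label{eq:KQ}
|K_t-Q_r(t)|\le C\sqrt\varepsilon,\quad r\in\N,\ t\ge\max\{t_0,r+N\}.
\end{equation}

\emph{Step 3: compactness.} Since $\rho$ is bounded and the $s_j$ are consecutive, we have $|\bar\rho(x+1)-\bar\rho(x)|\le C/J$. Hence \eqref{eq:Q}, \eqref{eq:mass} and \eqref{eq:KQ} yield $\limsup_t|K_{t+1}-K_t|\le C(\sqrt\varepsilon+1/J)$. As $J$ and $\varepsilon$ are arbitrary,
\begin{equation}\label{eq:slow}
K_{t+1}-K_t\to0.
\end{equation}
Fix $J$ and $\varepsilon$ again. The vectors $\alpha_r$ form a bounded set in $\R^{N+1}$. So there are $r_1<r_2<\cdots$ with $\|\alpha_{r_l}-\alpha_{r_1}\|_1\le\sqrt\varepsilon$ for all $l$. By \eqref{eq:Q} and \eqref{eq:KQ},
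$$
|K_{r_l+x}-K_{r_1+x}|\le C\sqrt\varepsilon,\quad l\in\N,\ x\ge t_0+N.
$$
We apply this to two integers $x,x'\ge t_0+N$ and let $l\to\infty$. By \eqref{eq:slow}, we get $|K_{r_1+x}-K_{r_1+x'}|\le C\sqrt\varepsilon$. Thus $(K_t)$ is a Cauchy sequence, and its limit is positive by Proposition \ref{prop:order}.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\Lambda=mne^{-\lambda t}$. Since $M_{m,n}$ increases in $m$ and $n$, it suffices to prove \eqref{eq:ratio} for bounded $\Lambda$. Cut the sequences into $k=\lfloor m/t^3\rfloor$ and $l=\lfloor n/t^3\rfloor$ words of length $t^3$ and two remainders. Let $W$ be the number of pairs of these words, one from each sequence, with local alignment score at least $t$. In the notation of Lemma \ref{lem:U}, we have $q=K_tt^6e^{-\lambda t}$, and $\nu=(K+o(1))\Lambda$ by Proposition \ref{prop:K}.

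Clearly $W\ge1$ implies $M_{m,n}\ge t$. Suppose that $M_{m,n}\ge t$ and $W=0$. Then some path of score at least $t$ is longer than $t^2$, or starts within distance $t^2$ of a cut, or starts in a remainder. By \eqref{eq:long} and \eqref{eq:upper}, this has probability at most
$$
Cmne^{-ct^2}+C\big(mn/t+(m+n)t^3\big)e^{-\lambda t}=o(\Lambda).
$$

Let $\pi^*$ be the maximum of $\pi_t$ over the shifts of $X$ by $0,\dots,t^3-1$. A union bound gives $\pi(\xi_1)\le t^6\pi^*$. For $y=t^6e^{-(\lambda/2+\varepsilon_0)t}$, condition \eqref{eq:E} therefore yields
$$
\BE\big[\pi(\xi_1)\mathbf 1\{\pi(\xi_1)>y\}\big]\le t^9\,\BE\big[\pi_t\mathbf 1\{\pi_t>e^{-(\lambda/2+\varepsilon_0)t}\}\big]=o(q).
$$
Moreover $k,l\ge t$ and $(k+l)y\to0$. Lemma \ref{lem:U} shows that $d_{TV}(W,P_\nu)=o(\Lambda)$, and \eqref{eq:ratio} follows.

If $\log m/\log n\to1$ and $\Lambda$ stays in a compact subset of $(0,\infty)$, then both $\log m$ and $\log n$ equal $(\lambda/2+o(1))t$. So \eqref{eq:ratio} applies to these $t$, and monotonicity in $t$ gives \eqref{eq:gumbel}.
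\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
We first show that \eqref{eq:E} follows if
\begin{equation}\label{eq:Lp}
\sum_{w\ge0}\big\|\BE[e^{\theta G(0,w)}\mid X]\big\|_p<\infty\quad\text{for some }p>1\text{ and }\theta>\frac{\lambda(p+1)}{2p}.
\end{equation}
Indeed, \eqref{eq:Lp} gives $\BE[\pi_t^p]\le Ce^{-p\theta t}$. The left-hand side of \eqref{eq:E} is then at most $Ce^{(p-1)(\lambda/2+\varepsilon_0)t-p\theta t}$, which is small enough for small $\varepsilon_0$.

Assume \eqref{eq:finite}, and cut paths into pieces as in the proof of Lemma \ref{lem:far}. Different pieces depend on different letters, so conditional expectations and $L^p$-norms factorize. A geometric series gives \eqref{eq:Lp}.

Conversely, assume \eqref{eq:E} and take $p>1$ with $(p-1)(\lambda/2+\varepsilon_0)\le\varepsilon_0$. Splitting at the threshold in \eqref{eq:E} and using \eqref{eq:upper}, we get $\|\pi_r\|_p\le Ce^{-\theta_1r}$, where $p\theta_1=\lambda+(p-1)(\lambda/2+\varepsilon_0)$. Choose $\theta$ strictly between $\lambda(p+1)/(2p)$ and $\theta_1\wedge\lambda$. Separating the scores above and below $\kappa|w|$ leads to
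$$
\big\|\BE[e^{\theta G(0,w)}\mid X]\big\|_p\le\sum_{r>\kappa|w|}e^{\theta r}\|\pi_r\|_p+\big(e^{(p-1)\theta\kappa|w|}\varphi_w(\theta)\big)^{1/p}.
$$
For small $\kappa>0$ this decays exponentially in $|w|$, so \eqref{eq:finite} holds for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Here we do not assume $\gamma<0$. In computing $G$, we may restrict to paths in which each maximal stretch of non-diagonal steps is a horizontal gap followed by a vertical gap, either of which may be empty. We bound $e^{\theta G(0,w)}$ by the sum of $e^{\theta s(\sigma)}$ over these paths and sort them by their number $k$ of diagonal steps. Minkowski's inequality and \eqref{eq:explicit} give
$$
\sum_{w\ge0}\big\|\BE[e^{\theta G(0,w)}\mid X]\big\|_p\le\sum_{k\ge0}\|m_\theta\|_{L^p(\mu)}^k(1+g(\theta))^{2k+2}<\infty.
$$
As \eqref{eq:explicit} is strict, the sum remains finite with an additional factor $e^{c|w|}$ for small $c>0$. Hence $\varphi_w(\theta)\le Ce^{-c|w|}$, and $\gamma<0$ by Jensen's inequality. Finally, $G(0,(1,1))\ge s(X_1,Y_1)$ and Lemma \ref{lem:basic} imply $\lambda\le\lambda_0$. So \eqref{eq:Lp} and \eqref{eq:E} hold, and Theorem \ref{thm:main} applies.
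\end{proof}

\section{Applications}\label{sec:appl}

\subsection{General substitution matrices}

Protein sequences are compared with matrices such as BLOSUM62, which satisfies \eqref{eq:diag}, and with non-uniform letter frequencies. The next result applies to all matrices and frequencies of this kind.

\begin{theorem}\label{thm:large}
Let $\BE[s(X_1,Y_1)]<0$. There is a constant $\Delta_0$, depending only on $\mu$ and $s$, such that \eqref{eq:gumbel} and \eqref{eq:ratio} hold whenever $\Delta+\delta\ge\Delta_0$.
\end{theorem}

In contrast to \cite{SY}, the gap penalties stay fixed as $t\to\infty$. The exponent is accordingly the gapped parameter $\lambda$ and not $\lambda_0$.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Put $\theta(p)=\lambda_0(p+1)/(2p)$ and $h(p)=\sum_a\mu(a)m_{\theta(p)}(a)^p$, so that $h(1)=1$. The probability measure $\zeta(a,b)=\mu(a)\mu(b)e^{\lambda_0s(a,b)}$ has two equal marginals $\zeta_1$. Writing $\mathrm{KL}$ for the relative entropy, we find
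$$
h'(1)=\mathrm{KL}(\zeta_1\,\|\,\mu)-\tfrac12\mathrm{KL}(\zeta\,\|\,\mu\otimes\mu)=-\tfrac12\mathrm{KL}(\zeta\,\|\,\zeta_1\otimes\zeta_1).
$$
If $\zeta$ were a product measure, then $2s(a,b)=s(a,a)+s(b,b)>0$ for all $a,b$, contrary to the negative mean. Hence $h'(1)<0$. It follows that $\|m_\theta\|_{L^p(\mu)}<1$ for some $p>1$ and $\theta>\theta(p)$. Since $g(\theta)\le e^{-\theta(\Delta+\delta)}/(1-e^{-\theta})$, inequality \eqref{eq:explicit} holds for large $\Delta+\delta$. The proof of Theorem \ref{thm:explicit} shows that Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Nucleotide scores}

Let $\cA$ have four letters, and let $s(a,a)=2$ and $s(a,b)=-d$ for $a\ne b$. The default scheme of the BLAST task \texttt{blastn} is $(d,\Delta,\delta)=(3,5,2)$. That of \texttt{megablast} is $(d,\Delta,\delta)=(4,0,5)$ after all scores are doubled.

\begin{theorem}\label{thm:dna}
For both schemes, \eqref{eq:gumbel} and \eqref{eq:ratio} hold for the uniform distribution $\mu$ and for all $\mu$ in a neighbourhood of it.
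\end{theorem}

The second scheme has no charge for opening a gap, so it lies outside any regime in which $\Delta$ is large.

\begin{proof}[Proof of Theorem \ref{thm:dna}]
In both cases $2$ and the odd number $-(\Delta+\delta)$ are values of $G$, so the normalization of the scores is satisfied. For uniform $\mu$ the mean score is negative, and $e^{2\lambda_0}/4<1$ gives $\lambda_0<\log2$. We may therefore take $p=3$ and $\theta=1/2$. The function $m_\theta$ is constant, and the left-hand side of \eqref{eq:explicit} equals
$$
\frac{e+3e^{-3/2}}4\Big(1+\frac{e^{-7/2}}{1-e^{-1}}\Big)^2<0.94
\quad\text{and}\quad
\frac{e+3e^{-2}}{4(1-e^{-5/2})^2}<0.94,
$$
respectively. These strict inequalities persist under small changes of $\mu$. We conclude as in the previous proof.
\end{proof}

\end{document}
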